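\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathsf M}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sinc}{sinc}
\allowdisplaybreaks

\begin{document}

\title[Dimension-free reverse H\"older exponents]{Dimension-free reverse H\"older exponents for Muckenhoupt weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a weight on $\R^n$ with Fujii--Wilson constant at most $\delta$ satisfies a reverse H\"older inequality with exponent $1+c/(\delta-1)$, where $c>0$ is an absolute constant. This removes the factor $2^n$ from a theorem of Parissis and Rela, and is optimal up to the value of $c$, for all $n$ and all $\delta>1$. For flat weights, $\delta\le 11/10$, we obtain the exponent $1/(5(\delta-1))$ with multiplicative constant $16$ in every dimension. As $\delta\to\infty$ any $c<1/2$ is admissible. The proofs use a concentration inequality for product measures and a hypercontractive square function estimate on random dyadic grids.
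\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Main definitions and background}
A \emph{weight} is a non-negative, locally integrable function on $\R^n$ which is not almost everywhere zero. Cubes are closed and have sides parallel to the axes, and $\ell(Q)$ is the sidelength of $Q$. We write $w(E)=\int_E w$ and $w_E=\fint_E w=w(E)/|E|$. With $\M f(x)\coloneqq\sup_{Q\ni x}|f|_Q$ denoting the non-centered maximal function, the Fujii--Wilson constant of $w$ is
\[
(w)_{A_\infty}\coloneqq\sup_Q\frac1{w(Q)}\int_Q\M(w\ind_Q).
\]
It is finite exactly for the weights in the Muckenhoupt class $A_\infty$, and it equals $1$ exactly for constant weights. Weights for which it is close to $1$ are called \emph{flat}.

Every $A_\infty$ weight satisfies, for some $r>1$ and $C\ge1$, the reverse H\"older inequality
\begin{equation}\label{e.rhi}
\fint_Q w^r\le C\Big(\fint_Q w\Big)^r\qquad\text{for all cubes }Q.
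\end{equation}
For $\delta>1$ let $r_n(\delta)$ be the supremum of those $r$ for which \eqref{e.rhi} holds, with some $C$, for each weight on $\R^n$ with $(w)_{A_\infty}\le\delta$.

Hyt\"onen and P\'erez \cite{HP} proved that $r_n(\delta)-1\gtrsim_n1/\delta$. Hyt\"onen, P\'erez and Rela \cite[Theorem 2.3]{HPR} then showed that
\begin{equation}\label{e.hpr}
(w)_{A_\infty}\le\delta\quad\Longrightarrow\quad\text{\eqref{e.rhi} holds with }\ r=1+\frac1{2^{n+1}\delta-1}\ \text{ and }\ C=2.
\end{equation}
The correct behavior for flat weights was found by Parissis and Rela \cite{PR}, who proved
\begin{equation}\label{e.pr}
r_n(\delta)\ge1+\frac1{2^n(\delta-1)},\qquad\text{and on the line}\qquad r_1(\delta)\ge1+\frac1{\delta-1}.
\end{equation}
The second estimate is the counterpart of the sharp $A_1$ theorem of Bojarski, Sbordone and Wik \cite{BSW}. In the first one the factor $2^n$ comes from the Calder\'on--Zygmund decomposition, and it is remarked in \cite{PR} that it is unlikely to be optimal. To our knowledge \eqref{e.pr} has not been improved. It is, for instance, the estimate used in the recent work of Claros and Rela \cite{CR}.

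There is a parallel question for the John--Nirenberg inequality. Wik \cite{Wik} reduced the dimensional loss there to $O(\sqrt n)$ by bisecting one side of a cube at a time, and Cwikel, Sagher and Shvartsman \cite{CSS} studied whether the loss can be removed. We do not address that problem. Our proofs use the maximal function in an essential way, and not only the bound on mean oscillations which it provides.

\subsection{Description of main results}
For flat weights we have an explicit inequality in which the dimension does not appear at all.

\begin{theorem}\label{t.flat}
Let $w$ be a weight on $\R^n$ with $(w)_{A_\infty}\le\delta$, where $1<\delta\le 11/10$, and set $r_\delta\coloneqq\frac1{5(\delta-1)}$. Then for all cubes $Q$ and all $1\le r\le r_\delta$,
\[
\fint_Q w^r\le 16^{\frac{r-1}{r_\delta-1}}\Big(\fint_Q w\Big)^r.
\]
\end{theorem}

This range of exponents is larger than the one in \eqref{e.pr} whenever $n\ge4$, and also for $n=3$ if $\delta-1<3/40$. As $\delta\to1^+$ the exponent tends to infinity and, for fixed $r$, the constant tends to $1$. Both limits are now uniform in $n$.

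A different argument shows that the exponent is dimension-free for every value of $\delta$.

\begin{theorem}\label{t.all}
There is an absolute constant $c>0$ with the following property. If $w$ is a weight on $\R^n$ with $(w)_{A_\infty}\le\delta$ for some $\delta>1$, then for all cubes $Q$,
\[
\fint_Q w^r\le C_n\Big(\fint_Q w\Big)^r,\qquad 1\le r\le1+\frac c{\delta-1},
\]
where $C_n$ depends only on $n$.
\end{theorem}

For large $\delta$ we again have an explicit constant, which improves on \eqref{e.pr} in every dimension $n\ge2$.

\begin{theorem}\label{t.large}
For each $n$ and each $0<a<1/2$ there are $\delta_0$ and $C$, depending only on $n$ and $a$, such that \eqref{e.rhi} holds with $r=1+a/\delta$ whenever $\delta\ge\delta_0$ and $(w)_{A_\infty}\le\delta$.
\end{theorem}

Theorem~\ref{t.all} determines $r_n(\delta)-1$ up to an absolute factor.

\begin{corollary}\label{c.order}
For all $n\ge1$ and $\delta>1$,
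\[
\frac c{\delta-1}\le r_n(\delta)-1\le\frac2{\delta-1}.
\]
\end{corollary}

\begin{proof}
Only the upper bound remains. Let $r=1+2/(\delta-1)$, $\tau=1-1/r$ and $w(x)=|x_1|^{\tau-1}$, so that $w\notin L^r_{\mathrm{loc}}$. The function $|t|^{\tau-1}$ has infimum $1$ on the intervals $(s,1)$ and $(-s,1)$, where $0\le s<1$. Its average on the first is at most $1/\tau$. Since $s^\tau\le1-\tau+\tau s$, its average on the second is
\[
\frac{1+s^\tau}{\tau(1+s)}\le\frac{2-\tau}\tau=\delta .
\]
By scaling, symmetry and continuity, $\M w\le\delta w$. Hence $(w)_{A_\infty}\le\delta$.
\end{proof}

\begin{remark}
Two natural questions are left open. First, we neither prove nor disprove that the one-dimensional bound $r_1(\delta)\ge\delta/(\delta-1)$ persists in all dimensions. We miss its excess $1/(\delta-1)$ by an absolute factor, which is asymptotically $5$ as $\delta\to1^+$ and $2$ as $\delta\to\infty$. We have not computed the constant $c$, so \eqref{e.pr} may remain better in low dimensions when $\delta$ is not large. Second, for $\delta>11/10$ we do not know whether $C_n$ in Theorem~\ref{t.all} can be replaced by an absolute constant.
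\end{remark}

The proofs borrow several ideas. In Theorem~\ref{t.flat} we use Wik's way of bisecting cubes \cite{Wik}, together with an inequality of the type introduced by Maurey \cite{Mau}. In Theorem~\ref{t.all} we use Bonami's inequality \cite{Bon}, a comparison of Fourier multipliers in the manner of Bourgain \cite{Bou}, and an iteration in the manner of Rubio de Francia.

Section~\ref{s.aux} collects four auxiliary lemmas. Theorem~\ref{t.flat} is proved in \S\ref{s.flat}. Theorems~\ref{t.all} and~\ref{t.large} are proved in \S\ref{s.general}. From now on $C$ and $C_0$ denote absolute constants, and $C$ may change from line to line.

\section{Some auxiliary results}\label{s.aux}

\subsection{Reduction to continuous weights}

\begin{lemma}\label{l.smooth}
To prove \eqref{e.rhi}, with given exponent and constant, for all weights with $(w)_{A_\infty}\le\delta$, it suffices to treat those which are continuous and positive.
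\end{lemma}

\begin{proof}
The condition $\int_Q\M(w\ind_Q)\le\delta w(Q)$ for all $Q$ holds for constants and is invariant under translations. Since $\M$ is sublinear, it is also preserved by sums and averages. It therefore holds for $w*\zeta_t+t$, where $\zeta_t\ge0$ is a smooth, compactly supported approximate identity. These weights converge to $w$ in $L^1_{\mathrm{loc}}$ and almost everywhere as $t\to0^+$, and Fatou's lemma applies.
\end{proof}

\subsection{A concentration inequality}
The next lemma is a variant of Maurey's property $(\tau)$, and its proof is the usual tensorization. We write $t_-=\max(-t,0)$, and $\E_\sigma$ is the average over $\sigma\in\{\pm1\}^k$.

\begin{lemma}\label{l.tau}
For every $g:\{\pm1\}^k\to\R$,
\[
\fint_{[-1,1]^k}\max_{\sigma}\Big(g(\sigma)-\sum_{i=1}^k(\sigma_iy_i)_-\Big)\,dy\ \ge\ \mathcal L(g)\coloneqq\frac12\log\E_\sigma e^{2g(\sigma)}.
\]
\end{lemma}

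\begin{proof}
Let $k=1$. After adding a constant and reflecting, we may assume that $g(\pm1)=\pm a$ with $a\ge0$. The maximum equals $a$ for $y>0$, and $-a+(2a-|y|)_+$ for $y<0$. So the left side is $\frac12\int_0^1(2a-t)_+\,dt$, while the right side is $\frac12\log\cosh2a$. Both vanish at $a=0$, and their derivatives satisfy $\min(2a,1)\ge\tanh2a$.

For $k>1$, fix $y_1$ and average in the other variables. An average of maxima dominates the maximum of the averages. By induction the result is therefore at least
\[
\max_{\sigma_1}\big(G(\sigma_1)-(\sigma_1y_1)_-\big),\qquad G(\sigma_1)\coloneqq\mathcal L(g(\sigma_1,\cdot)).
\]
Now apply the case $k=1$ and note that $\mathcal L(G)=\mathcal L(g)$.
\end{proof}

\subsection{A reverse weak type inequality}
Stein's reverse weak type inequality \cite{Ste} carries the constant $2^n$; see \cite{IJN,Ler} for related lower bounds for $\M$. On the whole space this constant can be replaced by $2$. The lemma is needed only for Theorem~\ref{t.large}.

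\begin{lemma}\label{l.reverse}
Let $f\ge0$ be bounded with compact support, let $\lambda>0$, and put $E=\{\M f>\lambda\}$. Then $f(E)\le2\lambda|E|$.
\end{lemma}

\begin{proof}
The set $E$ is open and bounded. Let $d(x)$ be the $\ell^\infty$-distance from $x$ to $\R^n\setminus E$. For $u\in(-1,1)^n$ the map $x\mapsto d(x)u$ is a strict contraction in the $\ell^\infty$-norm. Hence $x\mapsto x+d(x)u$ is a bi-Lipschitz bijection of $\R^n$. It fixes $\R^n\setminus E$ pointwise, so it maps $E$ onto $E$, and its Jacobian is $1+u\cdot\nabla d\in(0,2)$. Thus $f(E)\le2\int_Ef(x+d(x)u)\,dx$. Averaging in $u$ gives
\[
f(E)\le2\int_E f_{\,x+d(x)[-1,1]^n}\,dx.
\]
Each cube $x+d(x)[-1,1]^n$ meets $\R^n\setminus E$, so the average of $f$ on it is at most $\lambda$.
\end{proof}

\subsection{The localization lemma}
In \S\ref{s.general} we average over translations, and so we first obtain estimates on all of $\R^n$. We call a pair $(f,h)$ of bounded, compactly supported functions \emph{$\delta$-admissible} if $0\le f\le h$ and
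\begin{equation}\label{e.adm}
\int_D\M(f\ind_D)\le\delta\int_Dh\qquad\text{for all cubes $D$ with }\ell(D)\le1.
\end{equation}

\begin{lemma}\label{l.local}
Let $\delta>1$, $r=1+q$ with $0<q\le1/\delta$, $A>0$ and $0<\kappa<1$. Suppose that every $\delta$-admissible pair on $\R^n$ satisfies
\begin{equation}\label{e.global}
\int f^r\le A\|f\|_1^r+\kappa\int h^r.
\end{equation}
Then \eqref{e.rhi} holds for all weights with $(w)_{A_\infty}\le\delta$, with a constant depending only on $n$, $A$ and $\kappa$.
\end{lemma}

\begin{proof}
We may assume that $w$ is continuous and that $\ell(Q)=1$. Define $\rho$ by $n\rho=4^{-2^{n+1}\delta}$, and let $Q^*$ be the cube concentric with $Q$ of side $1+\rho$. As in the doubling estimate of \cite{CR}, H\"older's inequality and \eqref{e.hpr} give
\[
w(Q^*\setminus Q)\le2\Big(\frac{|Q^*\setminus Q|}{|Q^*|}\Big)^{1/(2^{n+1}\delta)}w(Q^*)\le\frac12w(Q^*).
\]
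Thus $w(Q^*)\le2w(Q)$.

Put $s_j=\rho/(2j+2)^2$, and define concentric cubes by $Q_0=Q$ and $\ell(Q_{j+1})=\ell(Q_j)+2s_j$. They all lie in $Q^*$. The pair $(w\ind_{Q_j},w\ind_{Q_{j+1}})$ satisfies the inequality in \eqref{e.adm} whenever $\ell(D)\le s_j$, because such a cube either misses $Q_j$ or lies in $Q_{j+1}$. Rescaling \eqref{e.global}, we get
\[
\int_{Q_j}w^r\le As_j^{-nq}w(Q^*)^r+\kappa\int_{Q_{j+1}}w^r.
\]
Since $w$ is bounded on $Q^*$ and $q\le1$, iteration yields
\[
\int_Qw^r\le4A\rho^{-nq}\,w(Q)^r\sum_{j\ge0}\kappa^j(2j+2)^{2n}.
\]
Finally, $q\delta\le1$ implies $\rho^{-nq}\le n^n4^{n2^{n+1}}$.
\end{proof}

\section{Dimension-free reverse H\"older inequalities for flat weights}\label{s.flat}

Throughout this section $w$ is continuous and positive, $(w)_{A_\infty}\le1+\eps$ with $0<\eps\le1/10$, and
\[
\gamma\coloneqq\psi(2\eps),\qquad\text{where}\quad\psi(t)\coloneqq\log\frac{1+t}{1-t}.
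\]
The function $\psi$ is convex on $[0,1)$ and $\psi(0)=0$.

\subsection{Translating a cube}

\begin{lemma}\label{l.shift}
Let $P$ be a cube, let $v\in\R^n$, and put $d=\sum_i|v_i|$ and $P'=P+\ell(P)v$. Then
\[
w_{P'}\ge e^{-\gamma/2-2\gamma d}\,w_P.
\]
\end{lemma}

\begin{proof}
On any cube $S$ we have $\M(w\ind_S)\ge\max(w,w_S)$. Therefore
\[
\int_S(w-w_S)_-=\int_S(w-w_S)_+\le\int_S\big(\M(w\ind_S)-w_S\big)\le\eps w(S).
\]
It follows that
\begin{equation}\label{e.tv}
\Big|\frac{w(E)}{w(S)}-\frac{|E|}{|S|}\Big|\le\eps\qquad\text{for all measurable }E\subseteq S.
\end{equation}
Assume that $d>0$. Let $m=\lceil2d\rceil$ and $P_j=P+\frac jm\ell(P)v$ for $0\le j\le m$. Two consecutive cubes overlap in the proportion
\[
\omega=\prod_i\Big(1-\frac{|v_i|}m\Big)\ge1-\frac dm\ge\frac12.
\]
Applying \eqref{e.tv} in both of them gives
\[
(\omega-\eps)w(P_j)\le w(P_j\cap P_{j+1})\le(\omega+\eps)w(P_{j+1}).
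\]
By convexity $\psi(\eps/\omega)\le\gamma/(2\omega)$. Also $1/\omega\le1+2d/m$, because $d/m\le1/2$. Hence
\[
\log\frac{w_P}{w_{P'}}\le m\,\psi(\eps/\omega)\le\frac\gamma2(m+2d)\le\frac\gamma2(1+4d).\qedhere
\]
\end{proof}

By a \emph{box} we mean a rectangular parallelepiped with $k$ sides of length $2\ell$ and $n-k$ sides of length $\ell$, for some $\ell>0$ and $0\le k\le n$. It splits into $2^k$ cubes of side $\ell$, which we call its \emph{cells}. The hypothesis on $w$ concerns only cubes, but the following lemma shows that the maximal function also controls boxes.

\begin{lemma}\label{l.box}
Let $R$ be a box contained in a cube $Q$, with cells $P_\sigma$, $\sigma\in\{\pm1\}^k$. Then
\[
\Big(\E_\sigma\,w_{P_\sigma}^{1/\gamma}\Big)^\gamma\le e^{\gamma/2}\fint_R\M(w\ind_Q).
\]
\end{lemma}

\begin{proof}
We may assume that $R=[-1,1]^k\times[0,1]^{n-k}$ and $P_\sigma=\{y\in R:\sigma_iy_i\ge0\text{ for }i\le k\}$. Given $y\in R$ and $\sigma$, set $v_i=y_i$ if $i\le k$ and $\sigma_iy_i<0$, and set $v_i=0$ otherwise. The cube $P_\sigma+v$ contains $y$ and is contained in $R$. With $g(\sigma)=\frac1{2\gamma}\log w_{P_\sigma}$, Lemma~\ref{l.shift} gives
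\[
\log\M(w\ind_Q)(y)\ge-\frac\gamma2+2\gamma\max_\sigma\Big(g(\sigma)-\sum_{i\le k}(\sigma_iy_i)_-\Big).
\]
Average over $R$. Then apply Jensen's inequality on the left and Lemma~\ref{l.tau} on the right.
\end{proof}

\subsection{The proof of Theorem~\ref{t.flat}}
Let $\eps=\delta-1$ and $r=r_\delta=1/(5\eps)$. By Lemma~\ref{l.smooth} we may assume that $w$ is continuous and positive. The convexity of $\psi$ gives
\begin{equation}\label{e.gr}
\gamma r=\frac{\psi(2\eps)}{5\eps}\le2\psi(1/5)=2\log\frac32<1.
\end{equation}
Fix a cube $Q_0$, and let $B$ be the supremum of $w_Q^{-r}\fint_Qw^r$ over all cubes $Q\subseteq Q_0$. Our assumptions on $w$ ensure that $B<\infty$.

Take $Q\subseteq Q_0$ and normalize so that $|Q|=w_Q=1$. The function $F\coloneqq\M(w\ind_Q)-1$ is non-negative on $Q$, and $\int_QF\le\eps$. Bisect $Q$ in the first direction, then bisect both halves in the second direction, and continue cyclically. All the sets so produced are boxes. Let $R_j$ be the maximal ones on which the average of $F$ exceeds $\frac72\eps$, and write $F_{R_j}=x_j\eps$. The cube $Q$ itself is not selected, and each bisection halves the volume. Since $F\ge0$, we conclude that
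\[
\frac72<x_j\le7,\qquad\sum_jx_j|R_j|\le1.
\]
Almost everywhere outside $\bigcup_jR_j$ we have $w\le1+F\le1+\frac72\eps$, and so $w^r\le e^{7/10}$.

On $R_j$ we apply the definition of $B$ in each cell, and then Lemma~\ref{l.box}. This is possible because $r\le1/\gamma$ by \eqref{e.gr}. We obtain
\[
\fint_{R_j}w^r\le B\,\E_\sigma w_{P_\sigma}^r\le Be^{\gamma r/2}(1+x_j\eps)^r\le\frac32Be^{x_j/5}.
\]
The inequality $e^{x/5}\le0.58\,x$ holds at $x=7/2$ and at $x=7$, and hence between them by convexity. Summing in $j$ gives
\[
\int_Qw^r\le e^{7/10}+0.87\,B.
\]
Taking the supremum over $Q$, we find that $B\le e^{7/10}/0.13<16$. This is the theorem for $r=r_\delta$. The remaining exponents follow from H\"older's inequality, by interpolation with $r=1$.\qed

\section{Dimension-free exponents for general weights}\label{s.general}

Estimate \eqref{e.tv} is empty when $\delta\ge2$, so we need another way to move cubes. We use a randomly translated dyadic grid. The factor $2^n$ in \eqref{e.pr} reflects the possibility of a large jump of the dyadic martingale. We show that, on average over the grid, large jumps are paid for by the maximal function.

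\subsection{Random dyadic grids}
Let $\Omega=\R^n\times[0,1)^n$ with Lebesgue measure. For $(z,u)\in\Omega$ and $k\ge0$ put
\[
u_k\coloneqq2^ku-\lfloor2^ku\rfloor,\qquad x_k\coloneqq z-2^{-k}u_k,\qquad D_k\coloneqq x_k+2^{-k}[0,1]^n,
\]
where integer parts are taken coordinatewise. Thus $D_0\supset D_1\supset\cdots$ are the cubes containing $z$ in the dyadic grid with origin $x_0=z-u$. Let $\mathcal F_k$ be the $\sigma$-algebra generated by $x_0,\dots,x_k$, and let $\E_k$ be the corresponding conditional expectation. Functions on $\R^n$ are regarded as functions of $z$.

Let $\beta_0$ and $\beta_1$ be the uniform probability measures on $\{0,1\}^n$ and on $[0,1]^n$, respectively. In the variables $(x_0,u)$ we have $x_k=x_0+2^{-k}\lfloor2^ku\rfloor$, and the following facts are immediate.
\begin{itemize}
\item Each $x_k$ is distributed according to Lebesgue measure on $\R^n$.
\item Given $\mathcal F_k$, the point $z$ is uniformly distributed in $D_k$.
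\item Given $\mathcal F_k$, we have $x_{k+1}=x_k+2^{-k-1}b$, where $b$ has law $\beta_0$.
\end{itemize}
For a $\delta$-admissible pair $(f,h)$ we write
\[
X_k\coloneqq\E_kf=f_{D_k},\qquad\M_k\coloneqq\M(f\ind_{D_k})(z).
\]

\begin{lemma}\label{l.carleson}
If $0\le\Psi_0\le\Psi_1\le\cdots$ are finite and each $\Psi_k$ is $\mathcal F_k$-measurable, then
\[
\int_\Omega\sup_k\M_k\Psi_k\le\delta\int_\Omega h\sup_k\Psi_k.
\]
\end{lemma}

\begin{proof}
Put $\Psi_{-1}=0$. The sequence $\M_k$ is non-increasing, so $\sup_k\M_k\Psi_k\le\sum_j\M_j(\Psi_j-\Psi_{j-1})$. By \eqref{e.adm} we have $\E_j\M_j\le\delta\,\E_jh$. Integrate and sum the telescoping series.
\end{proof}

\subsection{A hypercontractive square function estimate}
We need to choose at random a cube of half the side of $D_k$ which contains $z$ and lies in $D_k$. Partition $(0,1)$, up to a countable set, into the intervals $(2^{-j-1},2^{-j})$, $j\ge1$, and their reflections about $1/2$. For almost every $y\in(0,1)^n$, let $I(y)$ be the product of the intervals containing $y_1,\dots,y_n$. Then
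\begin{equation}\label{e.whitney}
2y-b\in[0,1]^n\qquad\text{for all }b\in I(y).
\end{equation}
Moreover, if $y$ has law $\beta_1$ and $b$ is chosen uniformly in $I(y)$, then $b$ has law $\beta_1$ as well.

For non-negative $\phi\in L^2(\Omega)$, $k\ge0$, $\nu\in\{0,1\}$ and $x\in\R^n$, define
\begin{align*}
g_k(x)&\coloneqq\int_{[0,1)^n}\fint_{I(u_k)}\phi\big(x+2^{-k-1}(2u_k-b),u\big)\,db\,du,\\
\bar g_k^\nu(x)&\coloneqq\int g_k(x+2^{-k-1}b)\,d\beta_\nu(b),\\
N_k^\nu(x)&\coloneqq\big\|g_k(x+2^{-k-1}\,\cdot\,)\big\|_{L^p(\beta_\nu)},\\
V_k^\nu(x)&\coloneqq\big\|g_k(x+2^{-k-1}\,\cdot\,)-\bar g_k^\nu(x)\big\|_{L^p(\beta_\nu)}.
\end{align*}
The exponent $p$ is fixed in the next lemma. What matters is that it exceeds $2$ by an amount independent of $n$.

\begin{lemma}\label{l.square}
There is an absolute constant $\eta\in(0,1]$ such that, with $p=2+\eta$ and $\nu\in\{0,1\}$,
\[
\sum_{k\ge0}\int_{\R^n}(V_k^\nu)^2+\int_\Omega\sup_{k\ge0}N_k^\nu(x_k)^2\le C\|\phi\|_2^2.
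\]
\end{lemma}

\begin{proof}
Let $\hat\phi(\xi,u)$ be the unitary Fourier transform of $\phi$ in $z$. Put $\Phi(\xi)=\int|\hat\phi(\xi,u)|^2du$, so that $\int\Phi=\|\phi\|_2^2$. At scale $k$ we write
\[
\theta=2^{-k-1}\xi,\qquad\Lambda=\sum_{i=1}^n\log(1+\theta_i^2),\qquad\text{so that}\quad\log(1+|\theta|^2)\le\Lambda\le|\theta|^2.
\]

\emph{Step 1: decay of $\hat g_k$.} We have $\hat g_k(\xi)=\int\hat\phi(\xi,u)\chi(u)\,du$, where
\[
\chi(u)=\fint_{I(u_k)}e^{i\theta\cdot(2u_k-b)}db,\qquad\int|\chi|^2du=\prod_{i=1}^nm(\theta_i),\qquad m(t)\coloneqq\sum_J|J|\sinc^2\frac{|J|t}2.
\]
Here $J$ runs over the intervals of the partition of $(0,1)$, and $\sinc t=(\sin t)/t$. The function $m$ is continuous and is less than $1$ for $t\ne0$. It is at most $1-t^2/C$ near the origin, and it is $O(1/|t|)$ at infinity. The same is true of $\sinc^2$. Hence there is an absolute $\alpha>0$ such that both functions are bounded by $(1+t^2)^{-\alpha}$. In particular,
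\begin{equation}\label{e.decay}
\int|\chi|^2du\le e^{-\alpha\Lambda},\qquad|\hat g_k(\xi)|^2\le\Phi(\xi)e^{-\alpha\Lambda}.
\end{equation}

\emph{Step 2: the square function.} Let $\sigma_{il}$ be independent random signs. Bonami's inequality \cite{Bon} states that a square integrable function $F$ of these signs, with Walsh coefficients $F_S$, satisfies
\[
\|F\|_p^2\le\sum_S(p-1)^{|S|}|F_S|^2,\qquad p\ge2.
\]
Each of the measures $\beta_\nu$ is the law of a vector $b$ with coordinates $b_i=\frac12+\sum_{l\ge1}a_l\sigma_{il}$, where $0\le a_l\le2^{-l}$. For $\nu=0$ take $a_1=1/2$ and $a_l=0$ for $l>1$, and for $\nu=1$ take $a_l=2^{-l-1}$.

Apply Bonami's inequality to $g_k(x+2^{-k-1}b)-\bar g_k^\nu(x)$, for fixed $x$. Its coefficient for $S=\emptyset$ vanishes. For $S\neq\emptyset$ the coefficient is a function of $x$ whose Fourier transform has modulus
\[
|\hat g_k(\xi)|\prod_{(i,l)\in S}|\sin a_l\theta_i|\prod_{(i,l)\notin S}|\cos a_l\theta_i|.
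\]
By Plancherel's theorem,
\[
\int(V_k^\nu)^2\le\int|\hat g_k(\xi)|^2\Big[\prod_{i,l}\big(1+\eta\sin^2a_l\theta_i\big)-\prod_{i,l}\cos^2a_l\theta_i\Big]\,d\xi.
\]
Put $\Sigma=\sum_{i,l}\sin^2a_l\theta_i$. Then $\Sigma\le\sum_i\sum_l\min(1,4^{-l}\theta_i^2)\le C_0\Lambda$, and the bracket is at most
\[
e^{\eta\Sigma}-1+\Sigma\le2\Sigma e^{\eta\Sigma}.
\]
Choose $\eta=\min(1,\alpha/(2C_0))$. By \eqref{e.decay} the integrand is then at most
\[
C\,\Phi\,\Lambda e^{-\alpha\Lambda/2}\le C\,\Phi\min(|\theta|^2,|\theta|^{-\alpha/2}).
\]
The sum over $k$ of the last minimum is bounded uniformly in $\xi$ and $n$. Thus $\sum_k\int(V_k^\nu)^2\le C\|\phi\|_2^2$.

\emph{Step 3: the maximal function.} Let $\bar\phi(z)=\int\phi(z,u)\,du$ and $\phi_k(x)=\int\bar\phi(x+2^{-k}y)\,d\beta_1(y)$. Then $\phi_k(x_k)=\E_k\bar\phi$, so Doob's inequality gives $\|\sup_k\phi_k(x_k)\|_2\le2\|\phi\|_2$. The Fourier transform of $\bar g_k^\nu-\phi_k$ is $\int\hat\phi(\xi,u)H(u)\,du$, where
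\[
H(u)=\chi(u)\int e^{i\theta\cdot b'}d\beta_\nu(b')-\int e^{2i\theta\cdot y}d\beta_1(y).
\]
By Step 1, $\int|H|^2du\le4e^{-\alpha\Lambda}$.

On the other hand, let $u,b',y$ be independent with laws $\beta_1,\beta_\nu,\beta_1$, and let $b$ be uniform in $I(u_k)$. The coordinates of $2u_k-b+b'-2y$ are independent and bounded, and they have mean zero. Therefore
\[
\int|H|^2du\le\E\,|\theta\cdot(2u_k-b+b'-2y)|^2\le C|\theta|^2.
\]
Summing in $k$ as before, we get $\sum_k\|\bar g_k^\nu-\phi_k\|_2^2\le C\|\phi\|_2^2$. It remains to note that $N_k^\nu\le\phi_k+|\bar g_k^\nu-\phi_k|+V_k^\nu$, and to bound the suprema of the last two terms by their $\ell^2$ norms in $k$.
\end{proof}

\subsection{The proof of Theorem~\ref{t.all}}
The main estimate is the following.

\begin{proposition}\label{p.main}
Let $0<q\le\eta/4$ and $r=1+q$. Every $\delta$-admissible pair satisfies
\[
\int f^r\le\|f\|_1^r+Cq\,\delta^r\int h^r.
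\]
\end{proposition}

\begin{proof}
By homogeneity we may assume that $\delta\|h\|_r=1$.

\emph{Step 1: the choice of $\phi$.} For non-negative $\phi\in L^2(\Omega)$ put
\[
\Gamma_k\coloneqq\max_{j\le k}\max_\nu N_j^\nu(x_j),\qquad\Gamma\coloneqq\sup_k\Gamma_k,\qquad T\phi\coloneqq\sup_k\M_k^{1/2}\,\Gamma_k^{q/r}.
\]
The sequence $\Gamma_k$ is adapted and non-decreasing. Lemma~\ref{l.carleson}, H\"older's inequality and Lemma~\ref{l.square} give
\[
\|T\phi\|_2^2\le\delta\int_\Omega h\,\Gamma^{2q/r}\le\|\Gamma\|_2^{2q/r}\le1+C\|\phi\|_2,
\]
where we used $2q/r\le1$.

Choose $\phi^{(0)}>0$ with $\|\phi^{(0)}\|_2\le1$, and set $\phi^{(j+1)}=\max(\phi^{(0)},T\phi^{(j)})$. Since $T$ preserves order, this sequence is non-decreasing. It satisfies $\|\phi^{(j+1)}\|_2^2\le2+C\|\phi^{(j)}\|_2$, so its norms are bounded by an absolute constant. By monotone convergence its limit $\phi$ satisfies
\begin{equation}\label{e.fixed}
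\phi>0,\qquad\phi\ge T\phi,\qquad\|\phi\|_2\le C.
\end{equation}
From now on $g_k$, $N_k^\nu$, $V_k^\nu$ and $\Gamma_k$ refer to this $\phi$. In particular $\|\Gamma\|_2\le C$, and $g_k$ and $N_k^\nu$ are positive and finite almost everywhere.

\emph{Step 2: large jumps of $g_k$ are summable.} Define
\[
t_k^\nu(x,b)\coloneqq\frac{g_k(x)}{N_k^\nu(x-2^{-k-1}b)},\qquad\tau_k(x)\coloneqq\Big(\int t_k^1(x,b)^\eta\,d\beta_1(b)\Big)^{1/\eta}.
\]
We claim that
\begin{equation}\label{e.jumps}
\sum_k\iint g_k^2\,(t_k^\nu)^\eta\,\ind_{\{t_k^\nu>2\}}\,d\beta_\nu\,dx\le C,\qquad\sum_k\int g_k^2\,\tau_k^\eta\,\ind_{\{\tau_k>4\}}\,dx\le C.
\end{equation}
In the first integral replace $x$ by $x+2^{-k-1}b$. For fixed $x$, write $G(b)=g_k(x+2^{-k-1}b)$, and let $\bar g$, $N$, $V$ be the values of $\bar g_k^\nu$, $N_k^\nu$, $V_k^\nu$ at $x$. Then $\bar g\le N$ and $V\le2N$. Where $G>2N$ we have $G\le2(G-\bar g)$. So the integral in $b$ is
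\[
N^{-\eta}\int_{\{G>2N\}}G^p\,d\beta_\nu\le2^pN^{-\eta}V^p\le CV^2.
\]
The first bound in \eqref{e.jumps} now follows from Lemma~\ref{l.square}.

For the second bound, note that $\tau_k^\eta\le2^\eta+\int(t_k^1)^\eta\ind_{\{t_k^1>2\}}d\beta_1$. If $\tau_k>4$, then $2^\eta\le2^{-\eta}\tau_k^\eta$ can be absorbed in the left side. Thus the second bound follows from the first.

\emph{Step 3: $g_k$ controls the averages of $f$.} Let $P=x+2^{-k-1}[0,1]^n$, and consider a point
\[
(z,u)=\big(x+2^{-k-1}(2u_k-b),u\big),\qquad b\in I(u_k),
\]
occurring in the definition of $g_k(x)$. By \eqref{e.whitney}, $z\in P$. Also $x_k=x-2^{-k-1}b$ at this point, so $P\subset D_k$ and $\M_k\ge f_P$. Hence \eqref{e.fixed} gives, for almost every $x$,
\[
g_k(x)\ge f_P^{1/2}\int N_k^1(x-2^{-k-1}b)^{q/r}d\beta_1(b)=f_P^{1/2}\,g_k(x)^{q/r}\int t_k^1(x,b)^{-q/r}d\beta_1(b).
\]
By Jensen's inequality the last integral is at least $\tau_k(x)^{-q/r}$. Therefore $f_P^r\le g_k(x)^2\tau_k(x)^{2q}$. Taking $x=x_{k+1}$, we obtain
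\begin{equation}\label{e.dom}
X_{k+1}^r\le g_k(x_{k+1})^2\,\tau_k(x_{k+1})^{2q}\qquad\text{almost everywhere on }\Omega.
\end{equation}

Now set
\[
L_k\coloneqq16\,\Gamma_k^{2/r},\qquad\mu_k\coloneqq\max\Big(\tau_k(x_{k+1}),\ \frac{g_k(x_{k+1})}{N_k^0(x_k)}\Big).
\]
We have $g_k(x_{k+1})\le\mu_k\Gamma_k$, so \eqref{e.dom} implies $X_{k+1}/L_k\le(\mu_k/4)^2$. Using \eqref{e.dom} once more, together with $2q\le\eta/2$, we get
\[
X_{k+1}^r\log^+\frac{X_{k+1}}{L_k}\le2g_k(x_{k+1})^2\mu_k^{2q}\log^+\frac{\mu_k}4\le Cg_k(x_{k+1})^2\mu_k^\eta\,\ind_{\{\mu_k>4\}}.
\]
Write $x_{k+1}=x_k+2^{-k-1}b$. The pair $(x_{k+1},b)$ has distribution $dx\,d\beta_0$, and the second entry in $\mu_k$ is $t_k^0(x_{k+1},b)$. Thus \eqref{e.jumps} yields
\begin{equation}\label{e.over}
\sum_k\int_\Omega X_{k+1}^r\log^+\frac{X_{k+1}}{L_k}\le C.
\end{equation}

\emph{Step 4: stopping the martingale.} Let $L=\sup_kL_k$, so that $\int_\Omega L^r\le C$. For $\lambda>0$, let $\varsigma$ be the first $k$ with $\max(X_k,L_k)>\lambda$. This is a stopping time, and it is finite almost everywhere on $\{f>\lambda\}$. Hence $\int_{\{f>\lambda\}}f\le\int_{\{\varsigma<\infty\}}X_\varsigma$.

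If $X_\varsigma\le\lambda$, then $L>\lambda$. If $X_\varsigma>\lambda$, then either $\varsigma=0$, or $\varsigma=k+1$ with $L_k\le\lambda<X_{k+1}$. Therefore
\[
\int_{\{f>\lambda\}}f\le\lambda|\{L>\lambda\}|+\int_{\{X_0>\lambda\}}X_0+\sum_k\int_{\{L_k\le\lambda<X_{k+1}\}}X_{k+1}.
\]
Multiply by $q\lambda^{q-1}$ and integrate in $\lambda$, to obtain
\[
\int f^r\le\frac qr\int_\Omega L^r+\int_\Omega X_0^r+\sum_k\int_\Omega X_{k+1}\big(X_{k+1}^q-L_k^q\big)_+.
\]
The first term is at most $Cq$. The second is at most $\|f\|_1^r$, because $X_0\le\|f\|_1$ and $\int_\Omega X_0=\|f\|_1$. The third is at most $Cq$, by \eqref{e.over} and the inequality $s(s^q-t^q)_+\le qs^r\log^+(s/t)$. In view of our normalization, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.all}]
Let $q=c_1/\delta$, where $0<c_1\le\min(\eta/4,1)$. Then $\delta^q\le2$, so $Cq\delta^r\le2Cc_1\le1/2$ if the absolute constant $c_1$ is small enough. Proposition~\ref{p.main} and Lemma~\ref{l.local} give \eqref{e.rhi} with $r=1+c_1/\delta$, and with a constant depending only on $n$.

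If $\delta\ge11/10$, then $c_1/\delta\ge c_1/(11(\delta-1))$. If $\delta\le11/10$, we use Theorem~\ref{t.flat} instead, noting that $r_\delta\ge1+1/(10(\delta-1))$. Since smaller exponents are covered by H\"older's inequality, the theorem holds with $c=c_1/11$.
\end{proof}

\subsection{The proof of Theorem~\ref{t.large}}
Let $q=a/\delta$ and $r=1+q$, and fix $K>n$ with $2a<1-n/K$. Let $(f,h)$ be $\delta$-admissible with $\|f\|_1>0$, and put $\lambda_0=K^n\|f\|_1$. Using Lemma~\ref{l.reverse} at the levels $\lambda>\lambda_0$, we get
\begin{equation}\label{e.layer}
\int f^r=q\int_0^\infty\lambda^{q-1}f(\{f>\lambda\})\,d\lambda\le K^n\|f\|_1^r+2q\int_{\{\M f>\lambda_0\}}(\M f)^r.
\end{equation}

Suppose that $z\in P$ and $f_P>\lambda_0$. Then $\ell(P)<1/K$, so there is $k\ge0$ with $K\ell(P)\le2^{-k}<2K\ell(P)$. For this fixed $z$, the set of $u$ for which $P\subset D_k$ has measure $(1-2^k\ell(P))^n\ge1-n/K$. For such $u$ we have $\M_k\ge f_P$ and $X_k\ge(2K)^{-n}f_P$. Writing $\Psi_k=\max_{j\le k}X_j^q$ and taking the supremum over $P$, we conclude that
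\[
\int\sup_k\M_k\Psi_k\,du\ge\Big(1-\frac nK\Big)(2K)^{-nq}\,\M f(z)^r\qquad\text{whenever }\M f(z)>\lambda_0.
\]
On the other hand, Lemma~\ref{l.carleson} and the inequalities of H\"older and Doob give
\[
\int_\Omega\sup_k\M_k\Psi_k\le\delta\|h\|_r\big\|\sup_kX_k\big\|_r^q\le\delta\Big(\frac rq\Big)^q\int h^r.
\]
Inserting these two estimates in \eqref{e.layer}, we obtain \eqref{e.global} with $A=K^n$ and
\[
\kappa=\frac{2a}{1-n/K}\Big((2K)^n\,\frac rq\Big)^q.
\]
As $\delta\to\infty$ we have $q\to0$, and so $\kappa\to2a/(1-n/K)<1$. Hence for $\delta\ge\delta_0(n,a)$ the number $\kappa$ is bounded by a constant smaller than $1$ that depends only on $n$ and $a$. Lemma~\ref{l.local} completes the proof.\qed

\end{document}
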